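\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{framed,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\eps}{\epsilon}
\newcommand{\wts}{\mathbf{w}}
\newcommand{\dist}{\mathsf{dist}}
\newcommand{\opt}{\mathsf{opt}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\solve}{\mathsf{Solve}}
\newcommand{\rd}[1]{\lfloor #1\rfloor_\Lambda}

\begin{document}

\title{A Quasi-Polynomial Approximation Scheme\\ for Light Spanners in Planar Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The greedy algorithm of Alth\"ofer et al.\ (DCG 1993) approximates the minimum-weight $(1+\eps)$-spanner of an edge-weighted planar graph within a factor of $1+2/\eps$. Le, Solomon, Than, T\'oth and Zhang recently proved that the problem is NP-hard. They also obtained a constant factor, at the price of raising the stretch to $1+\eps\cdot 2^{O(\log^* 1/\eps)}$.

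We show that the optimum can be approached arbitrarily closely with \emph{no loss in stretch}. Given any edge-weighted planar graph, any stretch $t\ge1$ and any fixed $\delta>0$, our algorithm computes a $t$-spanner of weight at most $1+\delta$ times the minimum, in quasi-polynomial time. The running time does not depend on $t$, and the weights may be exponentially large. In particular, the problem is not APX-hard unless NP has quasi-polynomial-time algorithms.

Our technique is to \emph{slit} the graph recursively along a few shortest paths, keeping the two sides of the slits joined at polylogarithmically many vertices. A topological argument shows that the paths can be chosen to be light, to form a balanced separator, and to leave every distance constraint satisfiable exactly.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $G=(V,E,\wts)$ be a connected edge-weighted graph with $n$ vertices. A subgraph $H$ is a \emph{$t$-spanner}~\cite{PS89} if $\dist_H(u,v)\le t\cdot\dist_G(u,v)$ for all $u,v\in V$. We study the problem of finding a $t$-spanner $G_{\opt,t}$ of minimum total weight. In general graphs, for any fixed $t\ge3$, even a polylogarithmic approximation would give NP randomized quasi-polynomial-time algorithms~\cite{DKR16}. Much more can be hoped for in planar graphs.

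The greedy $(1+\eps)$-spanner of a planar graph weighs at most $1+2/\eps$ times the minimum spanning tree~\cite{ADDJS93}, and this bounds its approximation ratio. Le, Solomon, Than, T\'oth and Zhang~\cite{LSTTZ25} showed that the ratio can indeed be $\Omega(1/\eps)$, and asked for a ratio independent of $\eps$. Building on their work on Euclidean spanners~\cite{LSTTZ24}, they gave a polynomial-time \emph{bicriteria} algorithm. Its output has weight $O(1)\cdot\wts(G_{\opt,1+\eps})$ and stretch $1+\eps\cdot2^{O(\log^*1/\eps)}$.

For most network design problems in planar graphs, the goal is an approximation scheme rather than a constant factor. For spanners, schemes are known when every edge must be spanned by a path with boundedly many edges, so that Baker's shifting~\cite{Baker94} applies. Dragan, Fomin and Golovach~\cite{DFG11} treat planar graphs in which both $t$ and the integer weights are bounded by constants. Dehaleesan et al.~\cite{DMSST26} treat unweighted unit disk graphs with fixed $t\ge4$. With general weights the constraints are not local in this sense.

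\begin{question}\label{q:main}
Does the minimum-weight $t$-spanner problem have an approximation scheme in weighted planar graphs, when the stretch may not be relaxed? Or is it APX-hard?
\end{question}

\subsection{Our Main Contribution: An Approximation Scheme}

We give a quasi-polynomial-time approximation scheme.

\begin{theorem}\label{thm:main}
Given a connected planar graph $G=(V,E,\wts)$ with $\wts:E\to\{1,\dots,W\}$, a stretch $t\ge1$ and $\delta\in(0,1)$, a deterministic algorithm computes a $t$-spanner of weight at most $(1+\delta)\cdot\wts(G_{\opt,t})$ in time $(n\log 2W)^{\poly(\log n,\,1/\delta)}$.
\end{theorem}

Compared with~\cite{LSTTZ25}, the constant factor becomes $1+\delta$ and the loss in stretch disappears. The running time is quasi-polynomial in the bit length of the input, even for $\delta=1/\poly(\log n)$. It is not polynomial, and we leave open whether there is a polynomial-time scheme.

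The proof allows each edge its own distance bound. Given $\beta(e)\ge\wts(e)$ for all $e\in E$, call $H\subseteq E$ \emph{feasible} if $\dist_H(a,b)\le\beta(e)$ for every edge $e=ab$. Let $\opt$ be the minimum weight of a feasible set. For $\beta=t\cdot\wts$ the feasible sets are exactly the $t$-spanners, so Theorem~\ref{thm:main} is a special case of the following.

\begin{theorem}\label{thm:general}
Given $G$ and $\delta$ as above and arbitrary bounds $\beta\ge\wts$, a feasible set of weight at most $(1+\delta)\cdot\opt$ can be computed in time $(n\log 2W)^{\poly(\log n,\,1/\delta)}$.
\end{theorem}

Several earlier ideas enter the proof. The cycles formed by the omitted edges and their spanner paths are laminar, as observed and used in~\cite{LSTTZ25}. Separators made of light paths and a few jumps across faces go back to Arora et al.~\cite{AGKKW98}. Recursively guessing a simple separator that depends on the optimum is the approach of Adamaszek and Wiese~\cite{AW13}. Our main new ingredient is a separator that respects exact distance constraints (Theorem~\ref{thm:split}).

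\subsection{Consequences for Hardness}

Minimum spanners of unweighted planar graphs are NP-hard to compute for every $t\ge2$~\cite{BH98,Kob18}. With polynomially bounded weights, the problem is NP-hard for every $t>1$~\cite{LSTTZ25}, which excludes a fully polynomial scheme unless $\mathrm P=\mathrm{NP}$. Theorem~\ref{thm:main} limits how far these results can be strengthened.

\begin{corollary}
Unless $\mathrm{NP}\subseteq\mathrm{DTIME}(2^{\poly(\log n)})$, the minimum-weight $t$-spanner problem in planar graphs is not APX-hard, even when $t$ is part of the input.
\end{corollary}

\section{Technical Overview}

\subsection{Obstacles to the standard approach}

Consider two light trees joined by many long edges, like the rungs of a ladder. An optimal spanner may keep a single rung. Every other rung then imposes an upper bound on the sum of two distances, one in each tree, and all these bounds may be tight.

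This causes three difficulties. First, $G$ can be far heavier than the optimum, and sparsifying it may destroy the only good rung. So Klein's framework~\cite{Klein05}, which needs a light subgraph containing a near-optimal solution, has no evident starting point. Second, we cannot move the crossings of a separator to nearby portals, because any detour may violate a bound. Third, the paths of the optimal spanner would make ideal separators, since other spanner paths do not cross the cycles they form. But there are exponentially many candidates for such a path.

\subsection{A slitting framework in planar graphs}

Let $H$ be an optimal solution. Each edge $e\notin H$ forms a cycle $C_e$ with its shortest path in $H$. Suppose we buy a shortest path $P$ of $G$ whose two ends are not separated by any $C_e$. A cycle that crosses $P$ must cross back, and it can then be shortcut along $P$ without getting longer. So we can cut the graph open along $P$ at cost $2\wts(P)$ and lose no constraint. Moreover, $P$ is described by its two ends. We call $P$ a \emph{strand} if it is also short, of length at most $\wts(H)/k$ for a polylogarithmic $k$.

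\paragraph{Finding a balanced separator.}
We need a balanced separator made of $\tilde O(\sqrt k)$ strands and single edges. Straightening a separator of $H$ does not work, since a shortest path may lie far from the path it replaces and the balance is lost. We argue by contradiction instead. If no such separator exists, every closed route with few steps has a well-defined light side, and light sides add modulo 2. Using the fact that $H$ can be covered by $\tilde O(k)$ short pieces, we show that the light sides of the faces sum to the empty set. But they sum to the whole sphere.

\paragraph{Rerouting.}
Shortcuts along different strands interfere with each other: one shortcut can remove the return crossing that another one needs. For short cycles we avoid this by placing the ends of all strands on the same side of the cycle. For long cycles we show that, starting from either end of $e$, one can reach a small set of \emph{anchors} without crossing a strand and without wasting length. The shortest paths between anchors cross the strands at few vertices, and these become the portals.

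\paragraph{Dynamic programming.}
After $O(\log n)$ rounds of slitting, the graph falls into trivial regions, and every region along the way has polylogarithmically many portals. The algorithm guesses the slits and the distances between portals. With large weights these distances take too many values. We round them \emph{down} to a small set of numbers, and pay for the rounding by straightening one short piece of each path.

\section{Preliminaries}

We identify a subgraph with its edge set. The length of a walk counts edges with multiplicity. For a path $P$, the subpath between $u$ and $v$ is $P[u,v]$.

Every edge has a name. When an edge is duplicated, its copies are named by appending L or R. Ties between paths are broken by adding to each edge an infinitesimal whose order of magnitude is determined by its name. Thus shortest paths are unique in every subgraph, and their subpaths are shortest paths.

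Graphs are drawn on the sphere. A simple cycle has two open sides and two closed sides. It \emph{separates} two vertices if they lie in different open sides. In a triangulation, an edge set with all degrees even is the boundary modulo 2 of exactly two sets of triangles. These sets are complementary, and we call them its \emph{fillings}. Sums of sets are symmetric differences.

\begin{lemma}\label{lem:hit}
Suppose $\wts(J)\le\kappa\ell$, and we are given $s$ subsets of $J$, each of weight greater than $\ell$. Then some $O(\kappa\log 2s)$ edges of their union hit all of them.
\end{lemma}
\begin{proof}
By averaging, some edge lies in at least a $1/\kappa$ fraction of the sets not yet hit. Take it and repeat.
\end{proof}

\section{Slitting Planar Light Spanners}\label{sec:slit}

Assume $n\ge4$. Add \emph{dummy} edges to make $G$ a simple triangulation, and call its $2n-4$ triangles \emph{original}. We modify this triangulation step by step, maintaining the following.

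The current graph $\Gamma$ is a simple triangulation. Its \emph{real} edges are copies of edges of $G$, with the same weights and bounds, and they form a connected graph. Their ends are the \emph{real} vertices. Each real edge is \emph{owned} by one of its two triangles, initially an arbitrary one. Some edges are \emph{walls}, initially none, and every vertex that is not real lies on a wall. A set $H$ of real edges is \emph{feasible} if $\dist_H(a,b)\le\beta(e)$ for every real edge $e=ab$. A feasible set connects all real vertices.

\begin{definition}[region]
A \emph{region} $R$ is a maximal set of triangles connected across edges that are not walls.
\begin{itemize}
\item Its \emph{mass} is its number of original triangles.
\item $E(R)$ is the set of real edges owned by its triangles.
\item Its \emph{portals} are its real vertices that lie on walls.
\item The edges of its triangles that are not walls are \emph{inner}. All other edges of $\Gamma$, and their ends, are \emph{exterior} to $R$.
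\item Its \emph{holes} are the connected components of the graph of exterior edges.
\end{itemize}
\end{definition}

Every real inner edge belongs to $E(R)$. Hence $E(R)$ shares only portals of $R$ with the other real edges.

\begin{definition}[slit]
Let $P$ be a directed path of at least two real edges, none of whose internal vertices is exterior to $R$. To \emph{slit} $P$, replace each of its edges and internal vertices by a left and a right copy, and attach the other edges to the copies on their own side. Each edge copy is owned by the old triangle on its side. This opens a new face. Put a new vertex in it, joined by dummy edges to all vertices of the face. The two edges from the new vertex to the ends of $P$ become walls.
\end{definition}

The old triangles survive a slit, and the new ones are not original.

\begin{definition}[split]
A \emph{split} of $R$ is a list of \emph{items}. An item is either an inner edge, which becomes a wall, or a shortest path of the graph $E(R)$, which is slit. No internal vertex of a listed path may lie on another item. The regions into which $R$ falls are its \emph{children}. A \emph{$p$-split} has at most $p^2$ items, and each of its children has at most $p$ portals and at most $3/4$ of the mass of $R$.
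\end{definition}

An item is described by its type and its two ends. It creates at most two walls, so a $p$-split has at most $4p^2$ children. Splitting $R$ does not change the other regions, their portals, or their numbers of holes. Our main technical result is the following.

\begin{theorem}\label{thm:split}
Let $\Gamma$ have at most $\nu$ vertices, let $h\ge1$, and let $\eta\in(0,1)$. There is $p_0=\poly(h,\log\nu,1/\eta)$ with the following property. Let $H$ be feasible, and let $R$ be a region of mass $M\ge5$ with $p_R$ portals and at most $h$ holes. Then $R$ has a $(p_R+p_0)$-split such that:
\begin{enumerate}[(1)]
\item each child has at most one more hole than $R$;
\item the new graph has a feasible set of weight at most $\wts(H)+\eta\cdot\wts(H\cap E(R))$. This set contains all copies of edges of $H$ and of slit edges, and it agrees with $H$ in the other regions.
\end{enumerate}
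\end{theorem}

We prove it in Section~\ref{sec:structure}. The rest of this section derives Theorem~\ref{thm:general}. Put $r=\lceil\log_{4/3}2n\rceil$ and $\eta=\delta/(8r)$.

\begin{corollary}\label{cor:decomp}
For some $p=\poly(\log n,1/\delta)$, there is a recursion of $p$-splits, of depth at most $r$, after which all regions have mass at most $4$. The final graph has a feasible set $H^*$ that contains all edges created by slits and satisfies $\wts(H^*)\le(1+\eta)^r\opt$.
\end{corollary}
\begin{proof}
Start with an optimal solution and a single region, which has no portals or holes. In each round, apply Theorem~\ref{thm:split} in turn to every region of mass at least $5$. After $r$ rounds there are none. A round at most triples the number of vertices, so we may take $\nu=3^rn=n^{O(1)}$, $h=r$ and $p=rp_0$. The sets $E(R)$ partition the real edges, so a round multiplies the weight by at most $1+\eta$.
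\end{proof}

\subsection{Description of the Algorithm and Runtime Analysis}

We first restrict the distance values to be guessed. Put $q=\lceil p^2/\eta\rceil$. Let $\Lambda$ consist of all numbers $B$ and $B+\lfloor(1+1/q)^j\rfloor$, where
\begin{itemize}
\item $B$ is a sum of at most $2q$ terms, each an edge weight or a distance in $G$, and
\item $j\ge0$ is an integer with $(1+1/q)^j\le nW$.
\end{itemize}
Then $|\Lambda|\le n^{O(q)}\log 2W$. Let $\rd{x}$ be the largest element of $\Lambda\cup\{\infty\}$ that is at most $x$.

\begin{lemma}\label{lem:round}
Given a simple $u$--$v$ path $\pi$ in $G$, we can find a path $\pi'$ with $\wts(\pi')\le\wts(\pi)/q$ and $\dist_{\pi\cup\pi'}(u,v)\le\rd{\wts(\pi)}$.
\end{lemma}
\begin{proof}
Repeatedly remove from $\pi$ a maximal prefix of length at most $\wts(\pi)/q$, possibly trivial, and then one edge. This divides $\pi$ into at most $q$ pieces and at most $q$ single edges. Let $B$ be the total weight of the single edges plus the sum, over the pieces, of the $G$-distance between their ends. Let $z=\wts(\pi)-B$. If $z=0$, then $\wts(\pi)\in\Lambda$ and $\pi'$ can be trivial.

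Otherwise $z\ge1$. Some piece exceeds the distance between its ends by at least $z/q$. Let $\pi'$ be the shortest path in $G$ between these ends. Choose $j\ge0$ with $z/(1+1/q)<(1+1/q)^j\le z$. Then
\[
\dist_{\pi\cup\pi'}(u,v)\le B+(1-1/q)z\le B+(1+1/q)^j\le\wts(\pi),
\]
and the claim follows because distances are integers.
\end{proof}

A \emph{table} for a region assigns a value in $\Lambda\cup\{\infty\}$ to each pair of its portals. Real vertices and edges have images in $G$, which we denote by the same symbols. We also regard a table as a set of weighted \emph{virtual edges} on $V(G)$.

Let $R$ be a region, $\lambda$ a table for $R$, and $\mu$ a set of virtual edges. A set $F\subseteq E(G)$ is \emph{valid} for $(R,\mu,\lambda)$ if
\begin{enumerate}[(i)]
\item $\dist_F(x,y)\le\lambda(x,y)$ for all portals $x,y$ of $R$, and
\item $\dist_{F\cup\mu}(a,b)\le\beta(e)$ for all $e=ab\in E(R)$.
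\end{enumerate}

\begin{framed}
\noindent Procedure $\solve(R,\mu,\lambda)$.
\begin{enumerate}
\item If $R$ has mass at most $4$, the \emph{candidates} are the images of the subsets of $E(R)$ that contain all its edges created by slits.
\item Otherwise, go over all $p$-splits of $R$, with children $R_1,\dots,R_s$, and over all tables $\lambda_1,\dots,\lambda_s$ for the children. Compute
\[
F_j=\solve\Big(R_j,\ \mu\cup\bigcup_{i\ne j}\lambda_i,\ \lambda_j\Big)\qquad(1\le j\le s).
\]
If no call fails, $F_1\cup\dots\cup F_s$ is a candidate.
\item \emph{Straighten} each candidate $F$: for every two portals of $R$ connected in $F$, apply Lemma~\ref{lem:round} to their shortest path in $F$, and then add all the paths $\pi'$ to $F$.
\item Return the lightest valid straightened candidate. Fail if there is none.
\end{enumerate}
\end{framed}

The algorithm calls $\solve$ on the initial region with empty $\mu$ and $\lambda$. A valid set for this call is feasible in $G$.

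In Step 1, an edge not created by a slit is owned by an original triangle, so there are at most $2^{12}$ candidates. Regions have size $n^{O(1)}$. So Step 2 tries $n^{O(p^2)}$ splits, and at most $(|\Lambda|+1)^{4p^4}$ choices of tables for each. The recursion has depth at most $r$. The total time is therefore $(n\log2W)^{\poly(\log n,1/\delta)}$.

\subsection{Weight Analysis}

Fix the recursion and the set $H^*$ of Corollary~\ref{cor:decomp}. For a region $R$ in the recursion tree, let $H_R$ consist of the edges of $H^*$ that descend from $E(R)$. Vertices on walls are never duplicated, so $H_R$ shares only portals of $R$ with the real edges not descending from $E(R)$. Put $\lambda_R(x,y)=\rd{\dist_{H_R}(x,y)}$. Let $\mu_R$ be the union of the tables $\lambda_{R'}$, where $R'$ ranges over the siblings of $R$ and of its ancestors.

\begin{lemma}\label{lem:dp}
If $R$ has height $i$ in the recursion tree, then $\solve(R,\mu_R,\lambda_R)$ returns a set of weight at most $(1+\eta)^{i+1}\wts(H_R)$.
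\end{lemma}
\begin{proof}
It suffices to exhibit a candidate $F$ of weight at most $(1+\eta)^i\wts(H_R)$ that satisfies (ii) and has $\dist_F(x,y)\le\dist_{H_R}(x,y)$ for all portals $x,y$. Straightening then establishes (i) and multiplies the weight by at most $1+p^2/q\le1+\eta$.

If $R$ is a leaf, let $F$ be the image of $H_R$. For $ab\in E(R)$, the shortest $a$--$b$ path in $H^*$ consists of edges of $H_R$ and of maximal subpaths in the sets $H_{R'}$ above. Each such subpath joins two portals of $R'$, so it can be replaced by a virtual edge of $\mu_R$. This gives (ii).

Otherwise, consider the split of $R$ in the recursion and the tables $\lambda_{R_j}$. The recursive calls are $\solve(R_j,\mu_{R_j},\lambda_{R_j})$. By induction they succeed, and the union $F$ of their outputs has the required weight. A path in $H_R$ between portals of $R$ breaks into subpaths, each lying in some $H_{R_j}$ and joining portals of $R_j$. So (i) for the children gives $\dist_F\le\dist_{H_R}$ on the portals of $R$. Finally, every edge of $E(R)$ has a copy in some $E(R_j)$. Its bound is met in $F_j\cup\mu_{R_j}$, and the virtual edges coming from the siblings of $R_j$ can be replaced by paths in $F$. This gives (ii).
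\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
By Lemma~\ref{lem:dp} at the root, the output has weight at most $(1+\eta)^{2r+1}\opt\le e^{3\delta/8}\opt\le(1+\delta)\opt$.
\end{proof}

\section{Structural Properties}\label{sec:structure}

We now prove Theorem~\ref{thm:split}. Fix $\Gamma$, $H$ and $R$. The terms inner, exterior and hole refer to $R$, and mass counts only the original triangles of $R$. For an integer $k\ge h$ to be chosen later, put
\[
\ell=\wts(H\cap E(R))/k .
\]
For a real edge $e=ab\notin H$, let $\gamma_e$ be the shortest $a$--$b$ path in $H$. We call $C_e=\gamma_e\cup\{e\}$ a \emph{demand cycle}. It is \emph{short} if $\wts(\gamma_e\cap E(R))\le15\ell$, and \emph{long} otherwise. The next lemma is essentially the laminarity property of~\cite{LSTTZ25}.

\begin{lemma}\label{lem:laminar}
If two real vertices lie in a closed side of a demand cycle, so does their shortest path in $H$. Every demand cycle lies in a closed side of every other. The closed sides that avoid the interior of a fixed triangle are pairwise nested or interior-disjoint.
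\end{lemma}
\begin{proof}
If the path left the side of $C_e$, it would join two vertices of $\gamma_e$ by a subpath different from that of $\gamma_e$. This contradicts uniqueness. An edge $f$ lies in a closed side of $C_e$, and then so does $C_f$. Hence one open side of $C_e$ is disjoint from one open side of $C_f$, which gives the last statement.
\end{proof}

\begin{definition}[strand, route]
A \emph{strand} is a shortest path of the graph $H\cup E(R)$ that has length at most $\ell$ and whose ends are distinct and not separated by any demand cycle. A \emph{step} is a strand, an edge of $\Gamma$, or a path of exterior edges. A \emph{route} is a walk given as a concatenation of steps. The ends of its steps are its \emph{corners}.
\end{definition}

\subsection{A Balanced Route}

\begin{lemma}\label{lem:balanced}
For some $m=O(h\sqrt{k\log\nu})$, there is a closed route with at most $m$ steps such that:
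\begin{enumerate}[(1)]
\item no short cycle separates two of its corners;
\item every face of the plane graph formed by its edges has mass at most $3M/4$.
\end{enumerate}
\end{lemma}

The proof is a discrete version of Gromov's bound on the filling radius of a surface by the square root of its area~\cite{Gro83}. It uses sparse levels as in Lipton and Tarjan~\cite{LT79}, and the layering partition of Chepoi and Dragan~\cite{CD00}.

Call a closed route \emph{admissible} if it has at most $m$ steps and satisfies (1). Suppose the lemma is false. Then every admissible route has a face of mass greater than $3M/4$. The edges used an odd number of times have two fillings, and that face lies in one of them. The other has mass less than $M/4$. We call it the \emph{light filling} of the route.

\paragraph{Discarding the insides of short cycles.}

\begin{claim}\label{cl:short}
Any two vertices on a short cycle are joined by a route with at most $2h+31$ steps whose corners lie on their shortest path in $H$.
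\end{claim}
\begin{proof}
That path is a subpath of $\gamma_e$, where $C_e$ is the short cycle. Follow it. On reaching a hole, move in one step to the last vertex of the path in the same hole. This uses at most $h$ steps, and leaves at most $h+1$ subpaths of inner edges, of total length at most $15\ell$.

From each subpath, repeatedly remove a maximal prefix of length at most $\ell$ and then one edge. This gives at most $30+(h+1)$ parts in all. By Lemma~\ref{lem:laminar}, no demand cycle separates two vertices of $C_e$. So each nontrivial prefix can be replaced by a strand.
\end{proof}

For $u,v$ adjacent in $\Gamma$, let $\rho_{uv}$ be the edge $uv$. For other pairs on a common short cycle, let $\rho_{uv}$ be a fixed route from Claim~\ref{cl:short}. If $\rho_{uv},\rho_{vw},\rho_{wu}$ are defined and form an admissible route, let $L(\{u,v,w\})$ be its light filling. Extend $L$ additively to sets of triples. A set of triples is \emph{closed} if every pair of vertices lies in an even number of them.

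Regard each triangle $f$ of $\Gamma$ as a triple. Since $M\ge5$, we have $L(f)=\{f\}$. Therefore $\sum_fL(f)$ is the set of all triangles.

For a short cycle with vertices $c_1,\dots,c_s$ in order, its \emph{fan} is the set of triples $\{c_1,c_i,c_{i+1}\}$ with $1<i<s$. The map $L$ is defined on these triples, because all corners involved lie on one demand cycle.

By Lemma~\ref{lem:laminar}, the short cycles bound a laminar family of disks. Add the whole sphere to this family. For a member $D$, let $\Pi_D$ be $D$ with the interiors of its children in the family removed. Thus $\Pi_D$ is the sphere minus disjoint open disks, each bounded by a short cycle. Let $Z_D$ be the sum of the triangles in $\Pi_D$ and the fans of these bounding cycles. The set $Z_D$ is closed. In $\sum_DZ_D$, every triangle occurs once and every fan twice. So some $D$ satisfies
\begin{equation}\label{eq:nonzero}
L(Z_D)\ne\emptyset .
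\end{equation}

Fix this $D$. Write $Z=Z_D$, and let $\Pi$ be the subgraph of $\Gamma$ contained in $\Pi_D$. It is connected, and each of its faces is bounded by a triangle or a short cycle. Lemma~\ref{lem:laminar} gives two further properties.
\begin{enumerate}[(P1)]
\item The shortest path in $H$ between two real vertices of $\Pi$ lies in $\Pi$.
\item A demand cycle that separates two vertices of $\Pi$ is long and lies in $\Pi$.
\end{enumerate}
For (P2), note that a demand cycle that is short, or is not contained in $\Pi$, lies in the closure of one removed disk. Then $\Pi$ lies in one of its closed sides.

\paragraph{An auxiliary graph with few centers.}
A \emph{patch} is a path in $H\cap\Pi$ of length at most $\ell$, no two of whose vertices are separated by a demand cycle. Define an unweighted graph $A$ on $V(\Pi)$. Two vertices are adjacent in $A$ if they lie on a common face of $\Pi$, on a common patch, or in a common hole. Every edge $uv$ of $A$ has the following properties.
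\begin{enumerate}[(Q1)]
\item Some route from $u$ to $v$ has at most $2h+31$ steps and all its corners in $\Pi$.
\item Some walk in $\Pi$ from $u$ to $v$ stays within $A$-distance $2$ of $u$.
\end{enumerate}
Property (Q1) follows from Claim~\ref{cl:short}, (P1) and the definition of a step. Property (Q2) is clear for faces and patches. For a hole, take a $u$--$v$ path in the hole, and replace each excursion into a removed disk by a path along the boundary of that disk.

\begin{claim}\label{cl:centers}
There is a set $Y\subseteq V(\Pi)$ of $O(k\log\nu)$ \emph{centers} such that every vertex of $\Pi$ is within $A$-distance $3$ of a center.
\end{claim}
\begin{proof}
Apply Lemma~\ref{lem:hit} to the shortest paths of $H$ that lie in $\Pi\cap E(R)$ and are longer than $\ell$. Put the ends of the chosen edges in $Y$. Add one vertex of $\Pi$ from each hole that meets $\Pi$, and one real vertex $y_0$ of $\Pi$.

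Call a vertex of $\Pi$ \emph{marked} if it is a center or is exterior. A marked vertex is within $A$-distance $1$ of a center. If a shortest path of $H$ lies in $\Pi$ and is longer than $\ell$, then it reaches a marked vertex within length $\ell$. Indeed, its minimal prefix longer than $\ell$ contains an exterior edge or a chosen edge.

Suppose $v$ lies on a long cycle $C_e\subseteq\Pi$. In one direction, $\gamma_e$ extends from $v$ for more than $\ell$. Its part up to the first marked vertex is a patch. So $v$ is within $A$-distance $2$ of a center.

Now let $v$ be any unmarked vertex of $\Pi$. It is real. Follow the shortest path in $H$ from $v$ to $y_0$, which lies in $\Pi$ by (P1). Stop at the first vertex that is marked or lies on a long cycle contained in $\Pi$. This prefix has length at most $\ell$. A demand cycle separating two of its vertices would pass through one of its internal vertices, which is impossible by (P2). So the prefix is a patch, and $v$ is within $A$-distance $3$ of a center.
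\end{proof}

\paragraph{Layering.}
The \emph{level} of a vertex is its $A$-distance from $y_0$. Two vertices of level $i$ are in the same \emph{cluster} if they are connected in $A$ through vertices of level at least $i$. Put $s=\lceil\sqrt{|Y|}\,\rceil$.

\begin{claim}\label{cl:cluster}
Any two vertices $u,v$ in the same cluster have $\dist_A(u,v)=O(s)$.
\end{claim}
\begin{proof}
Let $i$ be their level. We may assume $i>s+1$. By (Q2), $u$ and $v$ are connected in $\Pi$ through levels at least $i-2$. By averaging, there is $j\in\{i-1-s,\dots,i-2\}$ such that at most $7|Y|/s\le7s$ centers have their level in $[j-3,j+3]$.

Let $U$ be the component containing $u$ and $v$ in the subgraph of $\Pi$ induced by the levels at least $j$. Let $U'$ be the component of $\Pi-U$ containing $y_0$. Every edge of $\Pi$ leaving $U'$ ends in $U$, at level exactly $j$. Let $Q$ be the set of these ends.

Both $U'$ and its complement are connected in $\Pi$. So the edges leaving $U'$ form a cycle in the planar dual of $\Pi$. Consecutive edges of this cycle share a face, and hence $Q$ induces a connected subgraph of $A$. Every vertex of $Q$ is within distance $3$ of one of at most $7s$ centers. Therefore $Q$ has $A$-diameter at most $49s+6$.

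Take a shortest path in $A$ from $u$ to $y_0$, and expand it by (Q2) into a walk in $\Pi$. This walk meets $Q$ within distance $2$ of a vertex of the path, whose level is then at least $j-2$. So $\dist_A(u,Q)\le i-j+4\le s+5$. The same holds for $v$.
\end{proof}

\paragraph{Conclusion of the proof.}
For a cluster of level $i\ge1$, all its neighbors at level $i-1$ lie in one cluster, its \emph{parent}. Its \emph{bag} is its union with its parent. Bags have $A$-diameter $O(s)$ by Claim~\ref{cl:cluster}. Every triple of $Z$ is a clique of $A$, so it lies in a bag.

For each pair $u,v$ in a common bag for which $\rho_{uv}$ is still undefined, define it by concatenating routes from (Q1). Now every pair in a common bag has a route with $O(hs)$ steps. All corners of these routes lie in $\Pi$; for the routes defined earlier this follows from (P1). Choose $m=O(hs)=O(h\sqrt{k\log\nu})$ to be at least three times this bound on the number of steps. By (P2), $L$ is then defined on every triple in a bag.

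Consider four vertices in a bag. In the sum of $L$ over their four triples, each route contributes twice to the boundary. So the sum has empty boundary, and it is either empty or the set of all triangles. Its mass is less than $4\cdot M/4$, so it is empty. Hence adding these four triples to a closed set keeps it closed and does not change its value under $L$.

We reduce $Z$ to the empty set by such additions, keeping all triples within bags. Let $v$ be a vertex of maximum level occurring in $Z$, and let $v'$ be a vertex in the parent of its cluster. Every triple of $Z$ containing $v$ lies in the bag of the cluster of $v$. For each such triple $\tau$ with $v'\notin\tau$, add the four triples of $\tau\cup\{v'\}$. Afterwards every triple containing $v$ has the form $\{v,v',x\}$. It would be the only triple containing the pair $\{v,x\}$, so there is none. Thus $v$ has disappeared, and the only vertex that may have appeared has a lower level.

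The process therefore ends with the empty set, so $L(Z)=\emptyset$. This contradicts~\eqref{eq:nonzero} and proves Lemma~\ref{lem:balanced}. \qed

\subsection{Rerouting through Few Portals}

Let $P_1,P_2,\dots$ be the strands of the route from Lemma~\ref{lem:balanced}, and put $H'=H\cup\bigcup_iP_i$. Each strand is the unique shortest path between its ends in $H'$. So any shortest path of $H'$, and in particular any other strand, meets it in a subpath or not at all.

Let $X$ be a vertex set containing the ends of all strands. A walk \emph{crosses $P_i$ outside $X$} if it has a subwalk, possibly a single vertex, that stays on $P_i$ and avoids $X$, such that the edges just before and just after it are not on $P_i$ and are attached to opposite sides of $P_i$. A walk is \emph{safe} if it crosses no strand outside $X$. Enlarging $X$ preserves safety.

\begin{lemma}\label{lem:reroute}
There is a set $X$ of $\poly(k,m,\log\nu)$ real vertices, containing the ends of all strands and of all nonempty intersections $P_i\cap P_j$, with the following property. For every real edge $e=ab\notin H'$, there is an $a$--$b$ walk in $H'$ of length at most $\wts(\gamma_e)$ that forms a safe closed walk together with $e$.
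\end{lemma}

\begin{proof}
We treat short and long cycles separately.

\paragraph{Short cycles.}
Let $C_e$ be short. By Lemma~\ref{lem:balanced}(1), it has a closed side $D$ with no corner in its interior. Consider the disks contained in $D$ that are bounded by $e$ and a simple path in $H'$ of length at most $\wts(\gamma_e)$. Choose a minimal one, $D'$.

Suppose a strand enters the interior of $D'$. Its ends are not in the interior, so it contains a chord of $D'$, that is, a subpath through the interior joining two vertices of the bounding path. The chord is a shortest path. Shortcutting along it gives a smaller disk, a contradiction. So no strand enters the interior of $D'$, and the boundary of $D'$ crosses no strand.

\paragraph{Drawing the long cycles.}
Thicken $\Gamma$ so that vertices become small disks and edges become bands. By Lemma~\ref{lem:laminar}, the long cycles $C_e$ with $e\notin H'$ bound a laminar family of disks. Shrink these slightly, the deeper ones more. Their boundaries become pairwise disjoint simple closed \emph{curves}, each following its cycle.

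We also draw each strand as a simple arc. Orient $P_i$, and let it run through each of its bands at an offset to the left proportional to $i$. Curves and arcs run parallel within bands and straight within vertex disks, in general position. Two strands keep their order along their common subpath. So their arcs cross at most twice, and only in the disks at the ends of that subpath.

We place the two ends of each arc so that no curve separates them. To see that this is possible, note that the components of the complement of the curves form a tree under adjacency. Those meeting a given vertex disk form a subtree. If the subtrees for the two ends of a strand were disjoint, some demand cycle would separate these ends.

The ends of the arcs and the crossing points of two arcs are the \emph{nodes}. There are at most $2m^2$ of them.

\paragraph{Removing bigons.}
We adapt the standard bigon removal argument (see~\cite{FM12}). An \emph{empty bigon} is a closed disk that contains no node and is bounded by a part of a curve and a part of a strand. The latter part is its \emph{base}.

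While an empty bigon exists, take a minimal one. A strand entering it would have to enter and leave through the curve side. A curve entering it would have to enter and leave through the base. Either would form a smaller empty bigon, so nothing enters it. Let its curve be the curve of $e$.
\begin{itemize}
\item If the curve side does not traverse $e$, replace it by a parallel copy of the base, just outside the bigon.
\item If the curve side traverses $e$, keep it. Replace the rest of the curve by a parallel copy of the base, just inside the bigon.
\end{itemize}
In both cases a walk in $H'$ is replaced by a subpath of a strand with the same ends, so the length does not increase. The curves remain simple and disjoint. No curve comes to separate the ends of a strand: in the first case no node changes sides, and in the second all nodes end up on one side. The number of crossings between curves and strands decreases, so the process terminates.

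The final curve of $e$ follows $e$ and an $a$--$b$ walk $\omega_e$ of length at most $\wts(\gamma_e)$. This walk uses only edges of $\gamma_e$ and of strands. Wherever the closed walk crosses a strand, the curve crosses the arc of that strand. So a stretch of the curve without crossings yields a safe walk.

\paragraph{Anchors.}
We choose three kinds of \emph{anchors}. The first kind are the ends of the strands and of their pairwise intersections.

A \emph{lobe} of $P_i$ is a part of a curve between two consecutive crossings with $P_i$ that have opposite directions. Its \emph{base} is the part of $P_i$ between these crossings. A lobe leaves and returns on the same side of $P_i$. So the lobe and its base bound a disk that is disjoint from the rest of $P_i$. This disk contains a node, since no empty bigon remains.

Lobes of $P_i$ with disjoint bases have disjoint disks, because the boundaries are disjoint and each base lies outside the other disk. Thus at most $2m^2$ bases are pairwise disjoint. As the bases are intervals of $P_i$, some $2m^2$ of their endpoints stab them all. For each $i$, the vertices whose disks contain these points are anchors of the second kind.

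Let $J=(H\cap E(R))\cup\bigcup_iP_i$, so that $\wts(J)\le(k+m)\ell$. If the curve of $e$ has a crossing, let $J_e$ be the set of edges of $J$ that $\omega_e$ uses before the first crossing or after the last. Apply Lemma~\ref{lem:hit} to the sets $J_e$ of weight greater than $\ell$. The ends of the chosen edges are anchors of the third kind.

There are $O(m^3+(k+m)\log\nu)$ anchors in all. A \emph{trunk} is the shortest path in $H'$ between two anchors. Let $X$ consist of the anchors and the ends of all intersections of a trunk with a strand. Then $|X|=\poly(k,m,\log\nu)$. Trunks are safe, since they enter and leave strands only at $X$.

It now suffices to find an $a$--$b$ walk in $H'$ of length at most $\wts(\gamma_e)$ that visits anchors $z$ and $z'$, in this order and possibly equal, such that the walk from $z'$ through $b$, $e$ and $a$ to $z$ is safe. We then replace the part from $z$ to $z'$ by a trunk.

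We will use the following observation. If a walk reaches a strand safely and then follows it up to the first anchor, it stays safe. Indeed, it cannot leave another strand on the way without meeting an anchor of the first kind.

\paragraph{Rerouting the long cycles.}
Suppose first that $\dist_{H'}(a,b)\le\wts(\gamma_e)-4\ell$. Take the shortest $a$--$b$ path in $H'$. If it meets no strand, we are done. Otherwise, at its first vertex on a strand and at its last, insert a trip along that strand to the first anchor and back. This adds at most $4\ell$ and gives the required walk. So we may assume
\begin{equation}\label{eq:noslack}
\dist_{H'}(a,b)>\wts(\gamma_e)-4\ell .
\end{equation}

If the curve of $e$ has no crossing, take $\omega_e$. Otherwise order its crossings from $a$ to $b$. Let $u$ be the first, on $P_i$, and let $v$ be the last, on $P_j$. The curve does not separate the ends of $P_i$, so it crosses $P_i$ equally often in both directions. Hence it has a lobe of $P_i$, whose base contains a stabbing point. For one of the two ends $u'$ of this lobe, $P_i[u,u']$ contains that point, and thus an anchor. Symmetrically, there is a crossing $v'$ with $P_j$ such that $P_j[v',v]$ contains an anchor. We have $u\le u'$ and $v'\le v$ along the curve.

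\emph{Case 1: $u'\le v'$.} Replace $\omega_e[u,u']$ by $P_i[u,u']$, and $\omega_e[v',v]$ by $P_j[v',v]$. Let $z$ be the first anchor on $P_i[u,u']$ and $z'$ the last anchor on $P_j[v',v]$. This is the required walk.

\emph{Case 2: $v'<u'$.} Both $\omega_e[u,u']$ and $\omega_e[v',v]$ have length less than $5\ell$. Otherwise a shortcut along the strand would save at least $4\ell$, contrary to~\eqref{eq:noslack}. These two subwalks cover $\omega_e[u,v]$, which thus has length less than $10\ell$.

By~\eqref{eq:noslack}, the distinct edges of $\omega_e$ weigh more than $\wts(\gamma_e)-4\ell$. Those outside $J$ belong to $\gamma_e\setminus E(R)$. They weigh less than $\wts(\gamma_e)-15\ell$, because $C_e$ is long. Therefore
\[
\wts(J_e)>15\ell-4\ell-10\ell=\ell ,
\]
and $\omega_e$ visits an anchor of the third kind no later than $u$ or no earlier than $v$. By symmetry, assume it visits such an anchor $z$ no later than $u$. Replace only $\omega_e[v',v]$ by $P_j[v',v]$, and let $z'$ be the last anchor on it. Since $u\le v'$, the new walk still visits $z$, and it is the required walk.
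\end{proof}

\subsection{Proof of Theorem~\ref{thm:split}}

Since $m=O(h\sqrt{k\log\nu})$, we can choose $k=O(h^2\eta^{-2}\log\nu)$ so that $2m/k\le\eta$. Take the route of Lemma~\ref{lem:balanced} and the set $X$ of Lemma~\ref{lem:reroute}, and add all real corners to $X$. Let $p_0=\poly(h,\log\nu,1/\eta)$ be an upper bound on $|X|+m$.

\paragraph{The split.}
Cut the strands into \emph{segments} at the vertices that are in $X$ or exterior. Two segments sharing an internal vertex coincide, since $X$ contains the ends of all intersections. A segment with at least two edges consists of inner edges, so it is a shortest path of $E(R)$. The items of the split are these segments, and the inner edges that are steps or one-edge segments.

Every real end of an item is in $X$ or is a portal of $R$. So each child has at most $p_R+|X|$ portals. A segment is determined by its ends, so there are at most $\binom{p_R+|X|}{2}+m\le(p_R+p_0)^2$ items.

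\paragraph{Mass and holes.}
Let $K$ be the plane graph formed by the route. Obtain $K'$ by replacing each slit segment with its two new walls. Then $K'$ is connected, and it consists of all new walls and some old exterior edges. Closing the slits turns $K'$ into $K$, so their faces contain the same original triangles. Each child lies in one face of $K'$, and hence has mass at most $3M/4$.

The exterior of a child consists of the old exterior, $K'$, and the edges of its siblings. The edges of each sibling form a connected graph that contains a new wall. So the exterior gains at most one component. This proves (1).

\paragraph{Feasibility and weight.}
Take all copies of the edges of $H'$. Strand edges outside $E(R)$ already belong to $H$ and are not duplicated, so nothing changes in the other regions. The weight exceeds $\wts(H)$ by at most
\[
2\sum_i\wts(P_i)\le2m\ell\le\eta\cdot\wts(H\cap E(R)).
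\]

A real edge in this set meets its own bound. Any other real edge $e$ has the safe closed walk of Lemma~\ref{lem:reroute}. Whenever this walk both enters and leaves a slit segment at internal vertices, without visiting an end of the segment in between, it does so on the same side. So each of its passages through the interior of a slit segment can be placed on one of the two copies. The walk thus lifts to the slit graph, where it joins the ends of $e$ with length at most $\wts(\gamma_e)\le\beta(e)$. This proves (2). \qed

\begin{thebibliography}{99}

\bibitem{AW13} A.~Adamaszek and A.~Wiese. Approximation schemes for maximum weight independent set of rectangles. In \emph{FOCS}, 2013.

\bibitem{ADDJS93} I.~Alth\"ofer, G.~Das, D.~Dobkin, D.~Joseph, and J.~Soares. On sparse spanners of weighted graphs. \emph{Discrete Comput. Geom.}, 9, 1993.

\bibitem{AGKKW98} S.~Arora, M.~Grigni, D.~Karger, P.~Klein, and A.~Woloszyn. A polynomial-time approximation scheme for weighted planar graph TSP. In \emph{SODA}, 1998.

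\bibitem{Baker94} B.~S. Baker. Approximation algorithms for NP-complete problems on planar graphs. \emph{J. ACM}, 41, 1994.

\bibitem{BH98} U.~Brandes and D.~Handke. NP-completeness results for minimum planar spanners. \emph{Discrete Math. Theor. Comput. Sci.}, 3, 1998.

\bibitem{CD00} V.~Chepoi and F.~Dragan. A note on distance approximating trees in graphs. \emph{European J. Combin.}, 21, 2000.

\bibitem{DMSST26} K.~Dehaleesan, L.~Morelle, K.~Simonov, F.~Soheil, and T.~Turek. Approximating minimum spanners in unit disk graphs and beyond. arXiv:2612.12884, 2026.

\bibitem{DKR16} M.~Dinitz, G.~Kortsarz, and R.~Raz. Label cover instances with large girth and the hardness of approximating basic $k$-spanner. \emph{ACM Trans. Algorithms}, 12, 2016.

\bibitem{DFG11} F.~F. Dragan, F.~V. Fomin, and P.~A. Golovach. Approximation of minimum weight spanners for sparse graphs. \emph{Theoret. Comput. Sci.}, 412, 2011.

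\bibitem{FM12} B.~Farb and D.~Margalit. \emph{A Primer on Mapping Class Groups}. Princeton University Press, 2012.

\bibitem{Gro83} M.~Gromov. Filling Riemannian manifolds. \emph{J. Differential Geom.}, 18, 1983.

\bibitem{Klein05} P.~N. Klein. A linear-time approximation scheme for planar weighted TSP. In \emph{FOCS}, 2005.

\bibitem{Kob18} Y.~Kobayashi. NP-hardness and fixed-parameter tractability of the minimum spanner problem. \emph{Theoret. Comput. Sci.}, 746, 2018.

\bibitem{LSTTZ24} H.~Le, S.~Solomon, C.~Than, C.~D. T\'oth, and T.~Zhang. Towards instance-optimal Euclidean spanners. In \emph{FOCS}, 2024. arXiv:2409.08227.

\bibitem{LSTTZ25} H.~Le, S.~Solomon, C.~Than, C.~D. T\'oth, and T.~Zhang. Approximate light spanners in planar graphs. arXiv:2505.24825, 2025.

\bibitem{LT79} R.~J. Lipton and R.~E. Tarjan. A separator theorem for planar graphs. \emph{SIAM J. Appl. Math.}, 36, 1979.

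\bibitem{PS89} D.~Peleg and A.~A. Sch\"affer. Graph spanners. \emph{J. Graph Theory}, 13, 1989.

\end{thebibliography}

\end{document}
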